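\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}[1]{\bigskip\noindent{\bf Proof of #1:}}
\newcommand{\eproof}{\hfill$\blacksquare$}

\begin{document}

\title{How Well Can Optimal Bailouts Be Approximated\\ in Financial Networks?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cheapest injection of capital that rules out self-fulfilling defaults in a network of $n$ banks. For every $\eps>0$, we prove that approximating its cost within a factor $n^{1-\eps}$ is NP-hard. The exponent is optimal: a greedy rule achieves a factor $n$, and a refinement achieves $O(n/\log n)$. The lower bound holds even if all debts have size one and every bank has at most three counterparties. It extends to any positive fixed or proportional failure cost, and to critically balanced networks. The same construction gives the optimal exponent for target set selection and for the minimum satisfying assignment of a monotone circuit. Polynomial lower bounds for those problems previously rested on conjectures stronger than $\mathrm{P}\ne\mathrm{NP}$.

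\medskip
\textsc{JEL Classification Codes:} C63, D85, G01, G28, G33

\textsc{Keywords:} Financial Networks, Bailouts, Credit Freezes, Hardness of Approximation, Target Set Selection
\end{abstract}

\section{Introduction}

When debts between banks form cycles, payments can freeze even though every bank could meet its obligations if its debtors met theirs. A regulator can end such a freeze by injecting capital. A bank that is brought back to solvency pays its creditors, some of whom can then pay their own, so a small injection in the right places may restart the whole system. The difficulty is to find those places.

Jackson and Pernoud (2023) formalize this as the problem of making all banks solvent in the worst equilibrium at minimum cost. They state that the problem is strongly NP-hard, and show that a greedy policy never spends more than half of the banks' total shortfall. This leaves a large question open. The optimum can be far below half of the shortfall, and hardness of exact optimization is compatible with getting close to it. How much must a regulator with limited computing power overpay?

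We answer this question up to a factor $n^{o(1)}$, where $n$ is the number of banks.

First, we show that for every $\eps>0$ it is NP-hard to tell networks that can be rescued for $n^{\eps}$ from networks that require $n^{1-\eps}$. The networks are as plain as one could ask: debts are reciprocal and of size one, and no bank has more than three counterparties.

Second, we show that this is essentially the worst that can happen. Always rescuing the bank closest to solvency costs at most $n$ times the optimum, and a polynomial-time refinement costs $O(n/\log n)$ times the optimum. Under the Exponential Time Hypothesis, we strengthen the lower bound to $n/2^{O(\sqrt{\log n\log\log n})}$.

Third, we show that the lower bound does not depend on creditors losing everything in a default. Any positive fixed or proportional failure cost suffices. The bound also holds when no bank can absorb the loss of a single payment.

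Our model is that of Jackson and Pernoud (2023), which builds on Eisenberg and Noe (2001) and Rogers and Veraart (2013). Jackson and Pernoud describe the problem as hard to approximate, but their reduction does not give an approximation bound.\footnote{It uses a graph with edge set $E$, reciprocal unit debts, and outside assets $1/2$ at each bank. Rescuing the banks in a given order then costs $|E|-k/2$, where $k$ counts the banks that precede at least one of their counterparties. In a connected graph, ordering by decreasing distance from a fixed bank attains the maximum $k=n-1$, so these instances are easy. On a path of four banks the optimum is $3/2$, while the vertex cover formula in their proof gives $2$. Their hardness statement is nonetheless true, and our proof does not rely on it.} Egressy and Wattenhofer (2021) and Klages-Mundt and Minca (2022) prove hardness results for other objectives in the best equilibrium.

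The strongest earlier bounds come from the literature on threshold contagion that followed Kempe, Kleinberg, and Tardos (2003). In \emph{target set selection}, one seeks the fewest nodes whose activation spreads to a whole graph. Chen (2009) rules out a factor $2^{\log^{1-\eps}n}$ unless NP has quasi-polynomial algorithms. Cordasco, Gargano, Rescigno, and Vaccaro (2015) extend this to partial incentives, a special case of the bailout problem. For the related problem of satisfying a monotone circuit with the fewest ones, Dinur and Safra (2004) prove NP-hardness of a factor $2^{\log^{1-o(1)}n}$. These factors are smaller than every power of $n$. Charikar, Naamad, and Wirth (2016) obtain $n^{1/2-\eps}$ for target set selection, assuming an average-case conjecture on planted dense subgraphs. Chlamt\'a\v{c}, Makarychev, and Vakilian (2023) give algorithms for circuits of bounded depth, and Guruswami, Lin, Ren, and Zheng (2026) give recent parameterized bounds. To our knowledge, no polynomial factor was known for any of these problems assuming only $\mathrm{P}\ne\mathrm{NP}$.

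Our proof does not use the PCP theorem, and it borrows several ideas. Encoding a witness by its neighborhood in a disperser is due to Umans (1999); see also Ta-Shma, Umans, and Zuckerman (2007). It yields polynomial gaps for circuits that compute a monotone function but may use negation, which a repayment cascade cannot do. Taking a conjunction over a perfect hash family is due to Marx (2013), whose circuit enumerates subsets of hash values and is therefore suited to solutions of very small size. Amplifying a gap with layers of copies of a circuit appears in Alekhnovich, Buss, Moran, and Pitassi (2001) and Eickmeyer, Grohe, and Gr\"uber (2008). One-way links in undirected graphs appear in Chen (2009). The main new step is a monotone circuit of polynomial size that decodes the disperser, by growing all candidate witnesses one bit at a time in a hash table. A second is a cyclic arrangement of such circuits that withstands intervention at any gate and loses almost nothing in size.

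\section{A Model of Defaults and Bailouts}

\subsection{Banks and Equilibria}

There are banks $1,\dots,n$ and a node $0$ representing outside creditors. Bank $j$ owes $D_{ij}\ge0$ to $i$. Bank $i$ has outside assets $p_i\ge 0$, interbank assets $D_i^A=\sum_{j\ge1}D_{ij}$, and liabilities $D_i^L=\sum_{j\ge0}D_{ji}$. All data are rational. The \emph{shortfall} of $i$ is $\theta_i=(D_i^L-p_i)^+$. A network is \emph{weakly balanced} if $\theta_i\le D_i^A$ for all $i$, so that all banks are solvent in the best equilibrium.

A \emph{policy} $\mathbf t\in\mathbb R_+^n$ injects $t_i$ into bank $i$ and costs $\sum_it_i$. A defaulting bank loses a share $a\in[0,1]$ of its assets and a fixed amount $b\ge0$. If each bank $j$ repays a fraction $\rho_j$ of its debts, then bank $i$ has assets $A_i=p_i+t_i+\sum_j\rho_jD_{ij}$, and it is \emph{solvent} if $A_i\ge D_i^L$. An equilibrium is a solution of
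\begin{equation}\label{eq}
\rho_i=\begin{cases}1&\text{if }A_i\ge D_i^L,\\[2pt] [(1-a)A_i-b]^+/D_i^L&\text{otherwise.}\end{cases}
\end{equation}
The right side is nondecreasing in $\rho$. By Tarski's theorem there is a least solution, the \emph{worst equilibrium}.

\subsection{The Regulator's Problem}

A policy is \emph{feasible} if all banks are solvent in the worst equilibrium, and $\OPT$ is the infimum of the costs of feasible policies. An algorithm has \emph{ratio} $r(n)$ if it always returns a feasible policy costing at most $r(n)\,\OPT$.

Except in Section \ref{partial}, we assume full failure costs, $a=1$, as Jackson and Pernoud do in their analysis of bailouts. The worst equilibrium is then the outcome of a \emph{cascade}. Start with no solvent banks, and repeatedly declare solvent any bank $i$ with
\[
t_i+\sum_{j\text{ already solvent}}D_{ij}\ \ge\ \theta_i .
\]
An optimal policy exists, since one need only choose the order in which banks become solvent and pay each its remaining shortfall.

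We call a network \emph{elementary} if $D_{ij}=D_{ji}\in\{0,1\}$ for all banks $i,j$, nothing is owed to outsiders, each bank has at most three counterparties, and each shortfall is $1$ or $2$. Elementary networks are weakly balanced.

\section{The Limits of Approximation}

\subsection{A Lower Bound}

Our main result is the following. All proofs are in the appendix.

\begin{proposition}\label{main}
Fix $\eps\in(0,1/2)$. It is NP-hard to distinguish between elementary networks of the following two kinds:
\begin{itemize}
\item[(i)] $\OPT\le n^{\eps}$.
\item[(ii)] For every $W\ge0$, every policy of cost $W$ leaves at most $n^{\eps}W$ banks solvent in the worst equilibrium. In particular, $\OPT\ge n^{1-\eps}$.
\end{itemize}
Hence, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm has ratio $n^{1-\delta}$ for any fixed $\delta>0$.
\end{proposition}

The total shortfall of an elementary network lies between $n$ and $2n$. Thus the half-shortfall guarantee of Jackson and Pernoud cannot be improved by a factor $n^{2\eps}$ on large networks, even among those that can be rescued with a fraction $n^{\eps-1}$ of the shortfall. The number of counterparties also cannot be lowered.\footnote{With at most two counterparties per bank, the network consists of paths and cycles. The cost of an order depends only on the acyclic orientation that it induces on the links, and it is a sum of local terms. Dynamic programming finds the minimum.}

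A stronger assumption gives a sharper bound. The Exponential Time Hypothesis implies that satisfiability of 3-CNF formulas with $m$ variables and at most $m$ clauses cannot be decided in time $2^{o(m)}$ (Impagliazzo, Paturi, and Zane, 2001).

\begin{proposition}\label{eth}
Under the Exponential Time Hypothesis, there is a constant $\kappa$ such that no polynomial-time algorithm has ratio $n/2^{\kappa\sqrt{\log n\log\log n}}$ on all sufficiently large elementary networks.
\end{proposition}

\subsection{An Upper Bound with the Same Exponent}

The \emph{cheapest-first} rule repeatedly picks the insolvent bank with the smallest remaining shortfall and pays that shortfall, which may be zero. Jackson and Pernoud show that it can overpay by a factor that grows linearly with $n$. It turns out that no efficient rule has a much better guarantee.

\begin{proposition}\label{alg}
In every network, the cheapest-first rule costs at most $n\,\OPT$. Moreover, for each integer $g$ with $1\le g\le n$, ratio $4\lceil n/g\rceil$ can be achieved in time $8^g$ times a polynomial in the input length. In particular, ratio $O(n/\log n)$ can be achieved in polynomial time.
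\end{proposition}

The second algorithm splits the banks into $g$ groups and searches over policies that treat the members of each group equally. This adapts a standard partitioning device (see Halld\'orsson, 2000).

\subsection{Where the Difficulty Comes From}\label{ideas}

A bank that needs both of two incoming payments acts as an AND gate, and one that needs either acts as an OR gate. Cascades therefore simulate \emph{monotone circuits}, by which we mean circuits whose gates are ANDs or ORs of two wires, with no constants. Write $[q]=\{1,\dots,q\}$. A circuit with inputs $[q]$ \emph{accepts} $S\subseteq[q]$ if it outputs $1$ when exactly the inputs in $S$ equal $1$.

The obstacle to a large gap is that the regulator can hedge. If inputs stand for the truth values of variables, then paying for both values of every variable only doubles the cost. The next lemma makes hedging useless.

\begin{lemma}\label{circuit}
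There is a constant $c$ with the following property. Let $\phi$ be a 3-CNF formula with $m\ge2$ variables and at most $m$ clauses, and let $q\ge m$ be a power of two. In time polynomial in $q$, one can build a monotone circuit $C$ with inputs $[q]$ and $s\le q^c$ gates such that:
\begin{itemize}
\item[(i)] If $\phi$ is satisfiable, then $C$ accepts a set of size at most $m^c$.
\item[(ii)] If $\phi$ is unsatisfiable, then $C$ accepts no set of size at most $q/2$.
\end{itemize}
\end{lemma}

The idea is to give each string $y\in\{0,1\}^m$ a small signature $\Gamma(y)\subseteq[q]$, in such a way that a set of $q/2$ inputs contains the signatures of at most $q^2$ strings. The circuit looks for a satisfying assignment all of whose prefixes have had their signatures paid for. It extends the surviving prefixes one bit at a time and stores them in a hash table. Without negation it cannot resolve collisions, and a collision may cause a false acceptance. However, a collision can never cause a false rejection. So the circuit runs the search for every hash function in a family and accepts only if all the searches do. One of those functions has no collisions.

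The circuit is much larger than its number of inputs, and a regulator could simply bail out its output gate. Both problems are solved by arranging many copies in a cycle. Fix $K\ge2$. For a vector $u$, let $u[k,v]$ denote $u$ with its $k$th coordinate replaced by $v$. For each layer $k\in[K]$ and each $u\in[q]^K$, take a copy $C_{k,u}$ of the gates of $C$, and call its output gate $(k,u)$. Wire input $v$ of this copy to the gate $(k-1,u[k,v])$, where layer $0$ means layer $K$. The resulting \emph{system} has $N=Kq^Ks$ gates.

Given a set $Z$ of gates, called \emph{seeds}, start with all gates off. Repeatedly switch on a gate that is a seed or whose AND or OR condition holds. Let $\cl(Z)$ be the set of gates that end up on.

\begin{lemma}\label{system}
If $\phi$ is satisfiable, then some $Z$ with $|Z|\le m^{cK}$ has $|\cl(Z)|=N$. If $\phi$ is unsatisfiable, then $|\cl(Z)|\le 3K4^Kqs\,|Z|$ for every $Z$.
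\end{lemma}

In the satisfiable case, each layer expands one coordinate from at most $m^c$ values to all $q$ values. In the unsatisfiable case, a layer can at most double the number of active outputs, apart from the effect of its own seeds. For large $K$, the size $s$ of a single copy is negligible next to $q^K$.

\begin{figure}[h]
\centering
\begin{tikzpicture}[bank/.style={circle,draw,minimum size=8mm,inner sep=0pt}]
\node[bank] (u) at (0,0) {$u$};
\node[bank] (a) at (2,0) {$e_1$};
\node[bank] (b) at (4,0) {$e_2$};
\node[bank] (c) at (5,1.3) {$e_3$};
\node[bank,fill=black!15] (d) at (6,0) {$e_4$};
\node[bank] (v) at (8,0) {$v$};
\draw[thick] (u)--(a)--(b)--(d)--(v);
\draw[thick] (b)--(c)--(d);
\draw[thick,dashed] (a)--(2,1.3) node[above] {\footnotesize next wire leaving $u$};
\end{tikzpicture}
\caption{A wire $e$ from gate $u$ to gate $v$. Each line is a pair of reciprocal unit debts. Bank $e_4$ has shortfall $2$, and $e_1,e_2,e_3$ have shortfall $1$. Solvency travels from $u$ to $v$ but not back.}
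\label{wire}
\end{figure}

The last step replaces each wire by the four banks in Figure \ref{wire}.

\begin{lemma}\label{network}
Let $c'=2c+8$. The system can be turned, in polynomial time, into an elementary network with $n=9N$ banks such that the following holds. If $\phi$ is satisfiable, then $\OPT\le2m^{cK}$. If $\phi$ is unsatisfiable, then every policy of cost $W$ leaves at most $8^Kq^{c'}W$ banks solvent.
\end{lemma}

Propositions \ref{main} and \ref{eth} follow from two choices of $q$ and $K$.

\section{Other Failure Costs and Network Structures}

\subsection{Partial Repayments}\label{partial}

In practice, creditors recover part of their claims. One might hope that the problem becomes easier as recovery improves, since without failure costs it is trivial.\footnote{Let $a=b=0$, and give every bank in a weakly balanced network some $\eta>0$. Any defaulting bank then leaves unpaid at least $\eta$ less than it fails to receive. Summing over the defaulting banks shows that there are none, so $\OPT=0$.} It does not.

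\begin{proposition}\label{costs}
Fix rational $a\in[0,1]$ and $b\ge0$, not both zero, and fix $\eps>0$. It is NP-hard to approximate $\OPT$ within a factor $n^{1-\eps}$ on weakly balanced networks.
\end{proposition}

\subsection{Thin Capital Buffers}

Jackson and Pernoud single out two benchmark classes. A network is \emph{exactly balanced} if $p_i+D_i^A=D_i^L$ for all $i$. It is \emph{critically balanced} if it is weakly balanced and $p_i+D_i^A-D_{ij}<D_i^L$ whenever $D_{ij}>0$.

Under exact balance, the cost of an order is the total of the debts whose debtor comes after the creditor. This is the minimum feedback arc set problem, for which ratio $O(\log n\log\log n)$ is achievable (Even, Naor, Schieber, and Sudan, 1998). Critical balance behaves very differently.

\begin{proposition}\label{critical}
For every $\eps>0$, it is NP-hard to approximate $\OPT$ within a factor $n^{1-\eps}$ on critically balanced networks in which each bank has at most two debtors.
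\end{proposition}

\subsection{Threshold Contagion}

In target set selection, each node of an undirected graph has an integer threshold, and it becomes active once that many of its neighbors are active. A target set is a set of initially active nodes that eventually activates all nodes. In the version with partial incentives, one instead pays one unit for each unit by which a threshold is lowered.

\begin{corollary}\label{tss}
For every $\eps>0$, each of the following is NP-hard to approximate within a factor $n^{1-\eps}$:
\begin{itemize}
\item[(i)] Target set selection, with or without partial incentives, on $n$-node graphs of maximum degree three with thresholds in $\{1,2\}$.
\item[(ii)] Target set selection on $n$-node graphs of maximum degree five with all thresholds equal to two.
\item[(iii)] The smallest size of a set accepted by a monotone circuit, where $n$ counts both inputs and gates.
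\end{itemize}
\end{corollary}

Ratio $n$ is trivial for these problems, so the exponent is again optimal.

\section{Discussion}

\subsection{Budgets and Netting}

Proposition \ref{main} also applies to a regulator who settles for saving as many banks as possible. Suppose it is known that spending $n^\eps$ can save all $n$ banks. Unless $\mathrm P=\mathrm{NP}$, no efficient method can guarantee to save more than $n^{\eps}$ banks per unit spent, however much it spends.

On the other hand, bilateral netting would erase every debt in an elementary network at no cost. The ability to net exposures can thus replace a problem that cannot be approximated by one that needs no public money at all.

\subsection{What Remains Open}

We have determined the exponent of the best polynomial-time ratio, but not its lower-order factor. Under the Exponential Time Hypothesis, the ratio lies between $n/2^{O(\sqrt{\log n\log\log n})}$ and $O(n/\log n)$, and we do not know where. Our results also concern the worst case. The hard networks rely on long cascades, and they do not preclude good policies for the core-periphery networks that Jackson and Pernoud analyze.

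\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Alekhnovich, M., S. Buss, S. Moran, and T. Pitassi (2001): ``Minimum Propositional Proof Length is NP-Hard to Linearly Approximate,'' \emph{Journal of Symbolic Logic}, 66, 171--191.
\item Charikar, M., Y. Naamad, and A. Wirth (2016): ``On Approximating Target Set Selection,'' \emph{APPROX/RANDOM}.
\item Chen, N. (2009): ``On the Approximability of Influence in Social Networks,'' \emph{SIAM Journal on Discrete Mathematics}, 23, 1400--1415.
\item Chlamt\'a\v{c}, E., Y. Makarychev, and A. Vakilian (2023): ``Approximating Red-Blue Set Cover and Minimum Monotone Satisfying Assignment,'' arXiv:2302.00213.
\item Cordasco, G., L. Gargano, A. Rescigno, and U. Vaccaro (2015): ``Optimizing Spread of Influence in Weighted Social Networks via Partial Incentives,'' arXiv:1512.06372.
\item Dinur, I., and S. Safra (2004): ``On the Hardness of Approximating Label-Cover,'' \emph{Information Processing Letters}, 89, 247--254.
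\item Egressy, B., and R. Wattenhofer (2021): ``Bailouts in Financial Networks,'' arXiv:2106.12315.
\item Eickmeyer, K., M. Grohe, and M. Gr\"uber (2008): ``Approximation of Natural W[P]-Complete Minimisation Problems Is Hard,'' \emph{IEEE Conference on Computational Complexity}.
\item Eisenberg, L., and T. Noe (2001): ``Systemic Risk in Financial Systems,'' \emph{Management Science}, 47, 236--249.
\item Even, G., J. Naor, B. Schieber, and M. Sudan (1998): ``Approximating Minimum Feedback Sets and Multicuts in Directed Graphs,'' \emph{Algorithmica}, 20, 151--174.
\item Guruswami, V., B. Lin, X. Ren, and X. Zheng (2026): ``On the Approximability of Parameterized Minimum Monotone Satisfying Assignment,'' arXiv:2607.06852.
\item Guruswami, V., C. Umans, and S. Vadhan (2009): ``Unbalanced Expanders and Randomness Extractors from Parvaresh--Vardy Codes,'' \emph{Journal of the ACM}, 56(4), Article 20.
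\item Halld\'orsson, M. (2000): ``Approximations of Weighted Independent Set and Hereditary Subset Problems,'' \emph{Journal of Graph Algorithms and Applications}, 4, 1--16.
\item Impagliazzo, R., R. Paturi, and F. Zane (2001): ``Which Problems Have Strongly Exponential Complexity?'' \emph{Journal of Computer and System Sciences}, 63, 512--530.
\item Jackson, M. O., and A. Pernoud (2023): ``Credit Freezes, Equilibrium Multiplicity, and Optimal Bailouts in Financial Networks,'' arXiv:2012.12861, draft of May 2023.
\item Kempe, D., J. Kleinberg, and \'E. Tardos (2003): ``Maximizing the Spread of Influence through a Social Network,'' \emph{KDD}.
\item Klages-Mundt, A., and A. Minca (2022): ``Optimal Intervention in Economic Networks Using Influence Maximization Methods,'' \emph{European Journal of Operational Research}, 300.
\item Marx, D. (2013): ``Completely Inapproximable Monotone and Antimonotone Parameterized Problems,'' \emph{Journal of Computer and System Sciences}, 79, 144--151.
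\item Rogers, L. C. G., and L. Veraart (2013): ``Failure and Rescue in an Interbank Network,'' \emph{Management Science}, 59, 882--898.
\item Ta-Shma, A., C. Umans, and D. Zuckerman (2007): ``Lossless Condensers, Unbalanced Expanders, and Extractors,'' \emph{Combinatorica}, 27, 213--240.
\item Umans, C. (1999): ``Hardness of Approximating $\Sigma_2^p$ Minimization Problems,'' \emph{FOCS}.
\end{list}}

\appendix
\section{Proofs}

We use the following case of the explicit extractors of Guruswami, Umans, and Vadhan (2009, Theorem 1.5).

\medskip\noindent{\bf Extractor Theorem.} \emph{There is a constant $c_0$ such that for all integers $m\ge2$ and $1\le\ell\le m/2$ there is a function $E:\{0,1\}^m\times\{0,1\}^d\to\{0,1\}^\ell$, with $2^d\le m^{c_0}$ and computable uniformly in time polynomial in $m$, with the following property. If $Y$ is uniform on a set of at least $2^{2\ell}$ strings, and $U$ is independent of $Y$ and uniform on $\{0,1\}^d$, then $E(Y,U)$ is within total variation distance $1/4$ of uniform.}

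\pf{Lemma \ref{circuit}}

\smallskip\noindent\emph{Step 1: Signatures.}
Write $q=2^\ell$ and identify $[q]$ with $\{0,1\}^\ell$. If $\ell\le m/2$, let $\Gamma(y)=\{E(y,\omega):\omega\in\{0,1\}^d\}$. Otherwise let $\Gamma(y)=\{1\}$. In both cases $1\le|\Gamma(y)|\le m^{c_0}$. For $S\subseteq[q]$, put
\[
\Lambda(S)=\{y\in\{0,1\}^m:\Gamma(y)\subseteq S\}.
\]
We claim that
\begin{equation}\label{list}
|S|\le q/2\quad\Longrightarrow\quad|\Lambda(S)|\le q^2 .
\end{equation}
If $\ell>m/2$, this holds because $2^m<q^2$. Otherwise, suppose it fails, and let $Y$ be uniform on $\Lambda(S)$. Then $E(Y,U)$ lies in $S$ with probability $1$, while a uniform element of $[q]$ does so with probability at most $1/2$. This contradicts the Extractor Theorem.

\smallskip\noindent\emph{Step 2: Hash functions.}
Find a prime $P$ with $mq^4<P<2mq^4$. For $r\in\mathbb Z_P$, define
\[
h_r(y)=\sum_{j=1}^my_jr^{j-1}\pmod P .
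\]
Two distinct strings have the same hash for at most $m-1$ values of $r$, since their difference gives a nonzero polynomial of degree less than $m$. As $\binom{q^2}{2}(m-1)<P$, every set of at most $q^2$ strings is mapped injectively by some $h_r$.

\smallskip\noindent\emph{Step 3: Registers.}
A \emph{register} $R$ consists of $2m$ wires $R(j,e)$, for $j\in[m]$ and $e\in\{0,1\}$. It \emph{contains} $y$ if $R(j,y_j)=1$ for all $j$. It \emph{equals} $y$ if, in addition, its other $m$ wires are $0$. It is \emph{empty} if all its wires are $0$.

Given a Boolean circuit for a function $f$ on $\{0,1\}^m$, we form a monotone circuit $\widehat f$ on a register as follows. Write any constants as $y_1\vee\neg y_1$ or $y_1\wedge\neg y_1$. Compute each gate together with its negation using De Morgan's laws, reading $y_j$ from $R(j,1)$ and $\neg y_j$ from $R(j,0)$. The size grows by at most a constant factor, and
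\begin{equation}\label{rail}
\begin{aligned}
\widehat f(R)&=f(y)&&\text{if $R$ equals $y$},\\
\widehat f(R)&\ge f(y)&&\text{if $R$ contains $y$},\\
\widehat f(R)&=0&&\text{if $R$ is empty}.
\end{aligned}
\end{equation}
The first line holds by construction, the second by monotonicity, and the third because $\widehat f$ has no constants.

\smallskip\noindent\emph{Step 4: The circuit.}
Let $z_1,\dots,z_q$ be the inputs, and let $S=\{v:z_v=1\}$. For each $r\in\mathbb Z_P$, stage $i\in\{0,\dots,m\}$, and address $w\in\mathbb Z_P$, there is a register $R_{r,i,w}$. At stage $0$, for all $r,w,j$, set
\[
R_{r,0,w}(j,0)=\bigvee_vz_v,\qquad R_{r,0,w}(j,1)=\bigwedge_vz_v .
\]
These registers contain $0^m$ if $S\ne\emptyset$. If $|S|\le q/2$, they are empty or equal $0^m$.

For $i\in[m]$ and $\gamma\in\{0,1\}$, define Boolean functions of $y$ by
\begin{align*}
F^{i,\gamma}_{r,w,j,e}(y)=1&\iff h_r(y[i,\gamma])=w\text{ and the $j$th bit of $y[i,\gamma]$ is $e$},\\
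G^{i,\gamma}_{v}(y)=1&\iff v\notin\Gamma(y[i,\gamma]).
\end{align*}
Circuits for these functions can be built in time polynomial in $q$. For $i\ge1$, set
\begin{equation}\label{step}
R_{r,i,w}(j,e)=\bigvee_{w'\in\mathbb Z_P}\ \bigvee_{\gamma\in\{0,1\}}\Big[\widehat F^{i,\gamma}_{r,w,j,e}(R_{r,i-1,w'})\wedge\bigwedge_{v\in[q]}\Big(z_v\vee\widehat G^{i,\gamma}_v(R_{r,i-1,w'})\Big)\Big].
\end{equation}
The output of $C$ is
\[
\bigwedge_{r\in\mathbb Z_P}\ \bigvee_{w\in\mathbb Z_P}\widehat\phi(R_{r,m,w}).
\]
Replace each large conjunction or disjunction by a tree of two-input gates. Every index ranges over a set of size polynomial in $q$. So $C$ is built in time polynomial in $q$, and it has at most $q^c$ gates for a constant $c$, which we take to be at least $c_0+1$.

\smallskip\noindent\emph{Step 5: Satisfiable formulas.}
Let $x$ satisfy $\phi$. Put $x^i=(x_1,\dots,x_i,0,\dots,0)$ and $S=\bigcup_{i=1}^m\Gamma(x^i)$, so that $1\le|S|\le m^c$. Fix $r$. We show by induction that some register at stage $i$ contains $x^i$. This is true at stage $0$.

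Suppose $R_{r,i-1,w'}$ contains $x^{i-1}$. Take $\gamma=x_i$, so that $x^{i-1}[i,\gamma]=x^i$, and take $w=h_r(x^i)$. Every $v$ either lies in $S$ or lies outside $\Gamma(x^i)$. By (\ref{rail}), the conjunction over $v$ in (\ref{step}) therefore equals $1$. The factor $\widehat F$ equals $1$ whenever $e=x^i_j$. Hence $R_{r,i,w}$ contains $x^i$.

At stage $m$, some register contains $x$, and $\widehat\phi$ equals $1$ on it. This holds for every $r$, so $C$ accepts $S$.

\smallskip\noindent\emph{Step 6: Unsatisfiable formulas.}
Let $|S|\le q/2$. By (\ref{list}) and Step 2, we can fix $r$ such that $h_r$ is injective on $\Lambda(S)$. We show by induction on $i$ that each $R_{r,i,w}$ is empty or equals a single string. This is true at stage $0$.

Assume it for stage $i-1$, fix $w$, and consider the term $(w',\gamma)$ of (\ref{step}) as $(j,e)$ varies. If $R_{r,i-1,w'}$ is empty, the term is always $0$. If it equals $y$, put $y'=y[i,\gamma]$. By (\ref{rail}), the term is $1$ exactly when
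\[
y'\in\Lambda(S),\qquad h_r(y')=w,\qquad e=y'_j .
\]
At most one string in $\Lambda(S)$ has hash $w$. So all terms that switch on any wire of $R_{r,i,w}$ switch on exactly the wires of that one string. This completes the induction.

Since $\phi$ is unsatisfiable, (\ref{rail}) gives $\widehat\phi(R_{r,m,w})=0$ for all $w$. Thus $C$ rejects $S$.\eproof

\pf{Lemma \ref{system}}
Suppose $\phi$ is satisfiable, and let $S$ be an accepted set with $|S|\le m^c$. Seed the gates $(K,u)$ with $u\in S^K$. Recall that these also form layer $0$. By induction on $k$, the gate $(k,u)$ is switched on for all $u\in[q]^k\times S^{K-k}$, because all inputs $v\in S$ of $C_{k,u}$ are on. At $k=K$, all output gates of layer $K$ are on. A monotone circuit whose inputs are all on has all its gates on, so a second pass through the layers switches on every gate.

Now suppose $\phi$ is unsatisfiable, and let $\sigma=|Z|$. If $\sigma=0$, nothing is switched on. If $\sigma>q^K/4^{K+1}$, then $N<4K4^Ks\sigma$, and the claimed bound holds because $q\ge2$. So assume
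\begin{equation}\label{small}
1\le\sigma\le q^K/4^{K+1}.
\end{equation}
Let $Z_k$ be the set of $u$ such that $C_{k,u}$ contains a seed, so that $\sum_k|Z_k|\le\sigma$. Switch gates on one at a time. At any given moment, let $Y_k$ be the set of $u$ such that $(k,u)$ is on, with $Y_0=Y_K$.

For a function $f$ on $[q]^K$, let $(M_kf)(u)=\frac1q\sum_vf(u[k,v])$. The operator $M_k$ is linear, preserves inequalities, and preserves the sum of a function's values. If $u\in Y_k\setminus Z_k$, then $C$ accepts the set of inputs of $C_{k,u}$ that are currently on. By Lemma \ref{circuit}, more than half of them are on. Hence, at every moment,
\begin{equation}\label{avg}
\one_{Y_k}\le\one_{Z_k}+2M_k\one_{Y_{k-1}}\qquad(k=1,\dots,K).
\end{equation}
Applying $M_K\cdots M_1$ averages over all coordinates, so iterating (\ref{avg}) gives
\[
\one_{Y_K}\le\psi+\frac{2^K|Y_0|}{q^K},\qquad\text{where}\quad\psi=\sum_{k=1}^K2^{K-k}M_K\cdots M_{k+1}\one_{Z_k}.
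\]
Here $\psi\ge0$ and $\sum_u\psi(u)\le2^{K-1}\sigma$. If $|Y_0|\le q^K/2^{K+1}$, then $\psi\ge1/2$ on $Y_K$, and so $|Y_K|\le2^K\sigma$. Since $Y_K=Y_0$, we have shown that at every moment
\begin{equation}\label{trap}
|Y_0|\le q^K/2^{K+1}\quad\Longrightarrow\quad|Y_0|\le2^K\sigma .
\end{equation}
The number $|Y_0|$ starts at zero and rises in steps of one. By (\ref{small}), $2^K\sigma+1\le2^{K+1}\sigma\le q^K/2^{K+1}$. So (\ref{trap}) prevents $|Y_0|$ from ever equaling $2^K\sigma+1$, and at the end $|Y_0|\le2^K\sigma$.

Summing (\ref{avg}) over $u$ gives $|Y_k|\le|Z_k|+2|Y_{k-1}|$. Hence $|Y_k|\le2^k(|Y_0|+\sigma)\le2\cdot4^K\sigma$ for all $k$. A copy with a gate that is on must contain a seed or have an input that is on. Each output gate feeds $q$ copies, so there are at most $\sigma+2qK4^K\sigma\le3qK4^K\sigma$ such copies. Each has $s$ gates.\eproof

\pf{Lemma \ref{network}}
We describe a graph, and each of its links stands for a pair of reciprocal unit debts. Each gate $v$ has a \emph{main bank}, also denoted $v$. Each wire $e$ from a gate $u$ to a gate $v$ has four banks $e_1,\dots,e_4$, with links
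\[
e_1e_2,\quad e_2e_3,\quad e_2e_4,\quad e_3e_4,\quad e_4v .
\]
In addition, the main bank $u$ and the banks $e_1$ of all wires leaving $u$ are linked in a path that starts at $u$. Every gate has two incoming wires, so there are $N+4\cdot2N=9N$ banks. Each has two or three counterparties.

The banks $e_4$ and the main banks of AND gates have shortfall $2$, and all other banks have shortfall $1$. To arrange this, let $p_i$ be the number of counterparties of $i$ minus $\theta_i$, which is nonnegative. The network is elementary.

The \emph{block} of a gate $u$ consists of its main bank and the banks of all wires leaving $u$. The blocks partition the banks. At most $2s(q+1)$ wires leave a gate, so a block has at most $1+8s(q+1)\le13sq$ banks.

Once a main bank is solvent, its whole block becomes solvent, and each wire leaving it delivers one unit to the main bank at its other end. Hence injecting $2$ into the main bank of each gate in $Z$ makes all blocks of $\cl(Z)$ solvent. By Lemma \ref{system}, $\OPT\le2m^{cK}$ if $\phi$ is satisfiable.

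Conversely, take a policy $\mathbf t$ of cost $W$. Let $Z$ be the set of gates whose block has a bank with $t_i\ge1$, so that $|Z|\le W$. We claim that all solvent banks lie in blocks of $\cl(Z)$. If not, let $i$ be the first bank in the cascade to violate this, and let $v\notin\cl(Z)$ be the gate of its block. Then $t_i<1$. Since debts and shortfalls are integers, $i$ has at least $\theta_i$ counterparties that are already solvent. They all lie in blocks of $\cl(Z)$, and hence outside the block of $v$.

Banks of the form $e_1,e_2,e_3$ have no counterparty outside their block. A bank $e_4$ has only one, and needs two. So $i$ is the main bank $v$, and at least $\theta_v$ of its incoming wires come from gates in $\cl(Z)$. Then $v\in\cl(Z)$, a contradiction.

If $\phi$ is unsatisfiable, Lemma \ref{system} now bounds the number of solvent banks by
\[
13sq\cdot3K4^Kqs\,W\le39\cdot8^Kq^{2c+2}W\le8^Kq^{c'}W,
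\]
where we used $K\le2^K$ and $39\le q^6$.\eproof

\pf{Proposition \ref{main}}
We reduce from 3-SAT. By adding unused variables, we may assume that $\phi$ has $m\ge2$ variables and at most $m$ clauses. Let $K=\lceil2c'/\eps\rceil$, and let $q$ be the least power of two that is at least $\max\{m,(2m^c)^{1/\eps},8^{2/\eps}\}$. Since $K$ is constant and $q$ is polynomial in $m$, the network of Lemma \ref{network} is built in polynomial time. By these choices,
\begin{equation}\label{param}
2m^{cK}\le(2m^c)^K\le q^{\eps K}\qquad\text{and}\qquad 8^Kq^{c'}\le q^{\eps K/2}q^{\eps K/2}=q^{\eps K}.
\end{equation}
As $n\ge q^K$, satisfiable formulas give networks of kind (i) and unsatisfiable formulas give networks of kind (ii).

Finally, given $\delta\in(0,1)$, take $\eps=\delta/3$. An algorithm with ratio $n^{1-\delta}$ spends at most $n^{1-2\eps}$ on networks of kind (i). It spends at least $n^{1-\eps}$ on networks of kind (ii), and so it distinguishes the two.\eproof

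\pf{Proposition \ref{eth}}
Apply Lemma \ref{network} with $K=\lceil m^{1/4}\rceil$ and $q=2^{K\lceil\log_2m\rceil}$. Since $q^K\le n\le9Kq^{K+c}$, we have $\log n=\Theta(K^2\log m)$ and $\log\log n=\Theta(\log m)$. The lower bound on $\OPT$ in the unsatisfiable case, divided by the upper bound in the satisfiable case, is
\[
\frac{n}{2m^{cK}8^Kq^{c'}}=\frac{n}{2^{O(K\log m)}}=\frac n{2^{O(\sqrt{\log n\log\log n})}} .
\]
For a large enough constant $\kappa$, an algorithm with the stated ratio would therefore decide satisfiability for all large $m$. Including the construction of the network, it would take time $n^{O(1)}=2^{O(\sqrt m\log m)}$. This contradicts the hypothesis.\eproof

\pf{Proposition \ref{alg}}
Let $\lambda$ be the largest payment made by the cheapest-first rule, and let $S$ be the set of banks that the rule has declared solvent just before that payment. Every bank outside $S$ still lacks at least $\lambda$ after being repaid by all of $S$. Under any feasible policy, the first bank outside $S$ to become solvent has been repaid only by banks in $S$, so it receives an injection of at least $\lambda$. Hence $\lambda\le\OPT$. The rule costs at most $n\lambda$, which proves the first claim and shows that $\lambda\le\OPT\le n\lambda$.

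If $\lambda=0$, the rule is optimal. Otherwise, split the banks into $g$ nonempty groups of size at most $\lceil n/g\rceil$. Consider each $W=2^j\lambda$ with $0\le j\le\lceil\log_2n\rceil$, and each vector $(k_1,\dots,k_g)$ of nonnegative integers with sum at most $2g$. Use the cascade to test the policy that gives $k_hW/g$ to every bank in group $h$. Return the cheapest feasible policy found. For each $W$, there are $\binom{3g}{g}\le8^g$ vectors.

One of the values of $W$ satisfies $\OPT\le W\le2\,\OPT$. Let $\mathbf t^*$ be optimal, let $\tau_h$ be its largest entry in group $h$, and put $k_h=\lceil g\tau_h/W\rceil$. Then $\sum_hk_h\le g\,\OPT/W+g\le2g$. The corresponding policy is at least $\mathbf t^*$ in every coordinate, so it is feasible. It costs at most $2\lceil n/g\rceil W\le4\lceil n/g\rceil\OPT$. Taking $g=\lceil\log_2n\rceil$ for $n\ge2$ gives the last claim.\eproof

\pf{Proposition \ref{costs}}
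Start from an elementary network, and let $\OPT^0$ be its optimum under full failure costs.

If $b>0$, multiply all debts and outside assets by $b/3$. A defaulting bank then has $A_i<D_i^L\le b$, so it repays nothing. The optimum is $(b/3)\OPT^0$, and Proposition \ref{main} applies.

Suppose $b=0$ and $a>0$. Let $d_i$ and $\theta_i$ be the number of counterparties and the shortfall of $i$ in the elementary network, and put $M=9n/a$. Keep the interbank debts, let bank $i$ owe $M-d_i$ to outsiders, and set
\[
p_i=M-(1-a)d_i-a\theta_i\ \ge\ M-3 .
\]
Then $D_i^L=M$ and $p_i+d_i=M+a(d_i-\theta_i)\ge M$, so the new network is weakly balanced. We show that its optimum satisfies
\begin{equation}\label{sandwich}
a\,\OPT^0\le\OPT\le a(\OPT^0+1).
\end{equation}
The result then follows from Proposition \ref{main}, applied with a smaller $\eps$.

If $k$ counterparties of $i$ repay in full and the others repay the fraction $1-a$, then the assets of $i$ are
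\begin{equation}\label{assets}
M+t_i+a(k-\theta_i).
\end{equation}

For the upper bound, let $\mathbf t^0$ be optimal in the elementary network, and put $t_i=at_i^0+9/M$. This costs $a(\OPT^0+1)$. In any equilibrium, each bank repays at least the fraction $(1-a)(M-3)/M\ge1-a-3/M$. So a bank with at least $k$ solvent counterparties has assets no less than (\ref{assets}) minus $9/M$, which is $M+a(t_i^0+k-\theta_i)$. By induction along the cascade that $\mathbf t^0$ induces in the elementary network, every bank is solvent.

For the lower bound, take any policy $\mathbf t$. Let $S$ be the set of banks that $\mathbf t/a$ makes solvent in the elementary network. Let $\bar\rho$ equal $1$ on $S$ and $1-a$ elsewhere. A bank $i\notin S$ with $k$ counterparties in $S$ has $t_i/a+k<\theta_i$. By (\ref{assets}), its assets at $\bar\rho$ are below $M$. Thus the right side of (\ref{eq}), evaluated at $\bar\rho$, is at most $\bar\rho$. By Tarski's theorem, the worst equilibrium is at most $\bar\rho$, so all banks outside $S$ default in it. Hence, if $\mathbf t$ is feasible in the new network, then $\mathbf t/a$ is feasible in the elementary one. This proves (\ref{sandwich}).\eproof

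\pf{Proposition \ref{critical}}
Use the system of Lemma \ref{system}, with the parameters from the proof of Proposition \ref{main}. Create one bank for each gate, so that $n=N\ge q^K$. Each wire from $u$ to $v$ adds one unit to the debt of $u$ to $v$, and every bank also owes $2$ to outsiders. Choose $p_v\ge0$ so that $\theta_v=2$ for AND gates and $\theta_v=1+1/N$ for OR gates. Each bank has at most two debtors and $D_v^A=2\ge\theta_v$. Losing any one claim leaves it with at most $1<\theta_v$. So the network is critically balanced.

If $\phi$ is satisfiable, give $1/N$ to every bank and a further $2$ to each seed from Lemma \ref{system}. This is feasible, and by (\ref{param}) it costs at most $n^\eps+1$.

Under any policy, a bank with $t_v<1$ can become solvent only if its AND or OR condition holds. So the solvent banks lie in $\cl(\{v:t_v\ge1\})$. If $\phi$ is unsatisfiable, then Lemma \ref{system} and (\ref{param}) give $\OPT\ge N/(3K4^Kqs)\ge n^{1-\eps}$. Since $\eps$ can be taken arbitrarily small, the result follows.\eproof

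\pf{Corollary \ref{tss}}
In each part, we obtain a gap whose exponent tends to $1$ as $\eps$ tends to $0$.

(i) View an elementary network as a graph with thresholds $\theta_i$. Rounding a policy down to integers does not change its cascade, so the optimum with partial incentives equals $\OPT$. A target set $T$ gives a feasible policy of cost at most $2|T|$. A feasible policy $\mathbf t$ gives the target set $\{i:t_i\ge1\}$. So the minimum size of a target set lies between $\OPT/2$ and $\OPT$, and Proposition \ref{main} applies.

(ii) To a graph from (i), add nodes $w_1,\dots,w_{n+2}$, and link $w_i$ to $w_j$ whenever $1\le|i-j|\le2$. Link each original node $i$ with threshold $1$ to $w_i$, and then set all thresholds to $2$. The maximum degree is at most five. The nodes $w_1,w_2$ activate all the added nodes, after which the original nodes behave exactly as before. Conversely, the original nodes in any target set of the new graph form a target set of the old one. So the optimum rises by between $0$ and $2$, while the number of nodes becomes $2n+2$.

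(iii) Take $K$ and $q$ as in the proof of Proposition \ref{main}. Arrange copies of $C$ in a complete $q$-ary tree of depth $K$, each copy reading the outputs of its children, with $q^K$ distinct inputs at the leaves. The total size is $n\le2q^{K+c}\le q^{(1+\eps)K}$. By Lemma \ref{circuit} and induction on the depth, the circuit accepts a set of size at most $m^{cK}$ if $\phi$ is satisfiable, and only sets of size greater than $(q/2)^K$ otherwise. The gap is at least $(q/(2m^c))^K\ge q^{(1-\eps)K}\ge n^{1-2\eps}$.\eproof

\end{document}
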